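# Every admissible subsolution of the planar Euler equations is a vanishing viscosity limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all limits of smooth solutions of the unforced Euler equations on $\mathbb R^2$ with bounded energy, and all inviscid limits of the unforced Navier–Stokes equations with strongly convergent data. The only constraints are the linear momentum equation, positivity of the Reynolds stress, and the energy bound. In particular, every energy-conserving weak solution is a strong limit of smooth solutions. For a dense set of $L^2$ data, the Navier–Stokes solutions with that one fixed datum accumulate at every admissible subsolution, including some that are not weak solutions. The proof uses a single vortex dipole of small energy which, steered only by the initial data, imitates an arbitrary small Reynolds stress.

## 1. Introduction

Fix $T>0$. Let $L^2_\sigma$ be the space of divergence-free fields in $L^2(\mathbb R^2)$, with norm $\|\cdot\|$. Let $C_w$ be the space of weakly continuous maps $[0,T]\to L^2_\sigma$, with uniform weak convergence. Its bounded subsets are separable and metrizable.

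A *subsolution* is a field $u\in C_w$ together with a weakly measurable, bounded family $R_t$ of finite measures with values in the positive semidefinite matrices, such that
$$\partial_tu+\operatorname{div}(u\otimes u+R)+\nabla p=0\tag{1}$$
in distributions. Its *flux* is $S=u\otimes u+R$, and its *total energy* is $\int\operatorname{tr}S_t$. Weak solutions of the Euler equations are the case $R=0$.

For a continuous function $e(t)$, let $\mathcal S_e$ be the set of velocities of subsolutions with total energy at most $e(t)$ for a.e. $t$. It is convex and compact in $C_w$. The *admissible* subsolutions with datum $u_0$ form the set
$$\mathcal A(u_0)=\{u\in\mathcal S_{\|u_0\|^2}:u(0)=u_0\}.$$

A *smooth solution* means a $C^\infty$ finite-energy solution of the unforced Euler equations with compactly supported vorticity. We write $u^\nu[u_0]$ for the unique Leray solution of the unforced Navier–Stokes equations with viscosity $\nu$. By weak compactness, these solutions have limit points as $\nu\to0$, and all of them lie in $\mathcal A(u_0)$ [15]. The selection problem asks which elements of $\mathcal A(u_0)$ actually arise.

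### Previous results

For the linear transport equation, Ciampa, Crippa and Spirito [9] showed that smooth approximation is not a selection principle. They were motivated by the same question for the Euler equations. Their result was extended to bounded fields in [12], and to mollification and vanishing diffusivity in [11]. For the Euler equations the following is known.

* Convex integration gives many admissible weak solutions [13]. Every measure-valued solution is generated by *weak* solutions [23].
* Hölder continuous Euler flows on $\mathbb T^3$ are inviscid limits of weak Navier–Stokes solutions which need not be Leray solutions [6].
* Non-unique inviscid limits exist for the *forced* equations [5, 1]. Albritton, Colombo and Mescolini [1] state as open the question of which solutions can be seen in the vanishing viscosity limit.
* Unforced non-uniqueness with vorticity in $L^p$ was proved in 2026 [18, 8, 10]. A preprint entitled *Non-unique vanishing-viscosity solutions of 2D Euler with vorticity in $L^p$* is cited in [19]. I have not seen it, and I do not claim the mere non-uniqueness of inviscid limits as new. For vorticity in $L^p$, $p>1$, the viscous solutions are locally strongly compact, so all their limits are weak solutions.
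* Galeati [17] proved that the inviscid limit is unique and strong for Baire-generic $u_0\in L^2_\sigma$. He notes that, for a general $u_0\in L^2_\sigma$, even compactness of $u^\nu[u_0]$ in $L^2_{t,x}$ is unknown.

### New results

**Theorem 1.** *Let $(u,R)$ be a subsolution with total energy at most $E>0$. There are smooth solutions $u_n$ with $\|u_n\|^2\to E$ such that*
$$u_n\to u\ \text{ in }C_w,\qquad u_n\otimes u_n\to u\otimes u+R\ \text{ in distributions}.$$

**Corollary 2.**

(a) *Every weak solution in $C_w$ is a limit in $L^2_{\rm loc}([0,T]\times\mathbb R^2)$ of smooth solutions with bounded energy.*

(b) *The closure of the smooth solutions in $C([0,T];L^2)$ is exactly the set of weak solutions with $\|u(t)\|$ constant.*

(c) *Let $u_0\in L^2_\sigma$. A field $u$ is a $C_w$-limit of solutions $u^{\nu_n}[u_0^n]$ with $\nu_n\to0$ and $\|u_0^n-u_0\|\to0$ if and only if $u\in\mathcal A(u_0)$.*

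*The weak solutions in (a) and (b) are also limits, in the same norms, of smooth Navier–Stokes solutions with $\nu_n\to0$.*

**Theorem 3.** *There is a dense set of $u_0\in L^2_\sigma$ for which the set of $C_w$-limit points of $u^\nu[u_0]$, as $\nu\to0$, is all of $\mathcal A(u_0)$ and contains:*

(i) *uncountably many weak solutions with $\|u(t)\|=\|u_0\|$ for a.e. $t$, each attained strongly in $L^2((0,T)\times\mathbb R^2)$;*

(ii) *a weak solution with strictly decreasing energy;*

(iii) *fields that are not weak solutions.*

In particular, the compactness question in [17] has a negative answer on $\mathbb R^2$. The data in Theorem 3 are only shown to be in $L^2$. The proofs use the unbounded plane, and I make no claim about the torus or about anomalous viscous dissipation.

### The method

One convex integration step reduces the stress to size $1/\lambda$, at the price of gradients of size $\lambda^2$. Gronwall's inequality is then useless. Nevertheless, we find an exact smooth solution nearby.

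We discretize the vorticity into weak point vortices and add a tiny, fast dipole of strength $\Gamma$. The dipole can capture a weak vortex, turn with it, and leave in any direction. It can therefore follow a prescribed itinerary and carry momentum between the vortices. On average this produces any positive stress of size $\Gamma^2$. Instabilities are suppressed by a feedback law, encoded through a fixed point theorem in the initial positions of distant vortices. The whole device costs energy $O(\Gamma^2\log^2\lambda)$, and we take $\Gamma=\lambda^{-1/3}$.

Dorsz and Glass [16] controlled point vortices with one rapidly moving vortex, driven externally. Ours is not driven. Lemma 4 follows the energy method of Meyer [21]. The three-vortex invariants are classical [2]. Section 4 is a version of the step in [14, 7], and Section 6 uses the Baire method of [13].

## 2. Concentrated vortex patches

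Identify $\mathbb R^2$ with $\mathbb C$, so that $x^\perp=ix$. We normalize vorticity as $\omega=\frac1{2\pi}\operatorname{curl}u$. Then
$$u=\mathcal B*\omega=\nabla^\perp\psi,\qquad \mathcal B(z)=\frac{iz}{|z|^2},\qquad\psi=\log|\cdot|*\omega .$$
For compactly supported vorticities of mean zero, $\langle u,u'\rangle=-2\pi\int\psi\,\omega'$. For points $z_j$ with strengths $\gamma_j$, put
$$U_j(z)=\sum_{k\ne j}\gamma_k\mathcal B(z_j-z_k),\qquad H(z)=-\sum_{j<k}\gamma_j\gamma_k\log|z_j-z_k|.$$

We use the classical planar theory [20]. Smooth solutions are global, and are the inviscid limits in $C_tL^2$ of the Navier–Stokes solutions with the same data. Bounded compactly supported vorticity has a unique global evolution, which conserves $\iint\log|x-y|\,\omega(x)\omega(y)$. If such initial vorticities converge in $L^1$, with uniform bounds and supports, then the flows converge locally uniformly.

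**Lemma 4.** *There is an absolute constant $C_0$ with the following property. Let $M\ge\max(2,T)$ and $\epsilon=M^{-C_0}$. Take at most $M$ strengths with $1/M\le|\gamma_j|\le1$, and the initial vorticity $\sum\gamma_j\mu_j(0)$, where each $\mu_j(0)$ is the uniform probability density on a disc of radius $\epsilon$. Let $\mu_j(t)$ be the transported density and $z_j(t)$ its barycentre. As long as $t\le T$ and the barycentres have stayed at mutual distance at least $1/M$,*
$$\operatorname{supp}\mu_j\subset B(z_j,\sqrt\epsilon),\qquad|\dot z_j-U_j(z)|\le\epsilon,\qquad|H(z(t))-H(z(0))|\le\epsilon .$$

*Proof.* Here $\lesssim$ hides a factor $M^C$ with $C$ independent of $C_0$. Put $r=\sqrt\epsilon$, and work on an interval $[0,t_1]$ on which $\operatorname{supp}\mu_j\subset\bar B(z_j,r)$ for all $j$.

Let $\Delta_j(t)$ be $\iint\log|x-y|\,\mu_j\mu_j$ minus its initial value. The stability form of the Riesz rearrangement inequality [24, Theorem 1.1], after scaling, gives
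$$\|f_j\|_1^2\le C\Delta_j,\qquad f_j=\mu_j-\mu_j^*,$$
where $\mu_j^*$ is the uniform density on a best-approximating disc $B(a_j,\epsilon)$. This disc meets $\operatorname{supp}\mu_j$. Let $\Delta$ and $\eta$ be the suprema, over $j$ and $t\le t_1$, of $\Delta_j$ and of $\int|x-a_j|^2|f_j|$. Clearly $\eta\le Cr^2$.

If $h$ is harmonic on $B(z_j,4r)$, Taylor expansion at $a_j$ and the mean value property give
$$\Big|\int h\mu_j-h(z_j)\Big|\le C\|\nabla^2h\|_\infty\,\eta .$$
Hence $|\dot z_j-U_j|\lesssim\eta$. Since $\nabla H\cdot U=0$, also $|H(z(t))-H(z(0))|\lesssim\eta$. The interaction energy of distinct patches differs from $H(z)$ by $\lesssim\eta$. Conservation of energy therefore gives $\Delta\lesssim\eta$. In particular $\Delta\le\sqrt\epsilon$.

Let $m_j$ be the mass of $\mu_j$ outside $B(a_j,2\epsilon)$. Rescale $B(a_j,\epsilon)$ to the unit disc. The potential $\phi=\log|\cdot|*\mu_j^*$ is negative inside the disc and equals $\log|x|$ outside, so $f_j\phi\ge0$. By Hölder's inequality,
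$$m_j\le2\int f_j\phi=\Delta_j-\iint\log|x-y|\,f_jf_j\le\Delta+C\|f_j\|_1^{9/5}+C\|f_j\|_1^2\log\tfrac1\epsilon\le C\Delta^{9/10}.$$
In the original scale this gives $\Delta\lesssim\eta\lesssim\epsilon^2\Delta^{1/2}+\epsilon\Delta^{9/10}$. Thus $\Delta,\eta\lesssim\epsilon^4$ and $m_j\lesssim\epsilon^{18/5}$. The last two assertions follow on $[0,t_1]$.

Now consider a fluid particle at $z_j+\xi$ with $r/2\le|\xi|\le r$. The velocity induced there by $f_j$ is at most $C\|f_j\|_1/r+C\sqrt{m_j}/\epsilon\lesssim\epsilon^{4/5}$. Also $|a_j-z_j|\lesssim\epsilon^{5/2}$. Hence
$$|\dot\xi-\nabla^\perp\Psi(t,\xi)|\lesssim\epsilon^{4/5},\qquad\Psi=\gamma_j\log|\xi|+\Psi_2,$$
where $\Psi_2$ is the quadratic Taylor term of $\sum_{k\ne j}\gamma_k\log|\cdot-z_k|$ at $z_j$. We have $|\Psi_2|+|\partial_t\Psi_2|\lesssim r^2$ and $|\nabla\Psi|\lesssim1/r$. So $|\frac{d}{dt}\Psi|\lesssim\epsilon^{3/10}$ along the particle. Crossing the annulus would change $\Psi$ by at least $1/(2M)$, which is impossible for large $C_0$. This closes the bootstrap. ∎

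## 3. One dipole imitates arbitrary pair forces

Let $K$ be a large integer and $\sigma_0$ a small absolute constant. A pair $ab$ is *visible* in a configuration $X$ if the segment $[X_a,X_b]$ is at distance at least $1/K$ from all the other points.

**Definition 5.** A *controlled motion* consists of a number $0<\Gamma\le1$, strengths $\gamma_1,\dots,\gamma_n$ with sum zero, a Lipschitz curve $X:[0,T]\to\mathbb C^n$, and measurable weights $\alpha_{ab}(t)=\alpha_{ba}(t)\ge0$, such that
$$\gamma_a\dot X_a=\gamma_aU_a(X)+\sum_{b\ne a}\alpha_{ab}\,\mathcal B(X_a-X_b),\qquad\sum_{a<b}\alpha_{ab}=\frac{\Gamma^2}2,\tag{2}$$
and:

* (C1) $n\le K$, $|X_a|\le K$, $|X_a-X_b|\ge4/K$, and $1/K\le|\gamma_a|\le\sigma_0\Gamma$;
* (C2) $|H(X(t))-H(X(0))|\le\Gamma^2/2$;
* (C3) $\alpha_{ab}(t)>0$ only if $ab$ is visible in $X(t)$.

**Chains.** Under (C1), *any two points $X_a,X_b$ are joined by a chain of visible pairs of total length at most $|X_a-X_b|+2n/K$.* Indeed, minimize $\sum(|Y_{l+1}-Y_l|-2/K)$ over all chains from $X_a$ to $X_b$. A minimizer has no repeated points. If a link were not visible, inserting the obstructing point would lower the sum.

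**Proposition 6.** *Let $K\ge K_0(T)$. For every controlled motion there is a smooth solution $u$, with vorticity $\omega_u$, such that*
$$\big|\|u\|^2-4\pi H(X(0))\big|\le C\Big(\Gamma^2+\sum\gamma_a^2\Big)\log K$$
*and, for all $t\le T-1/K$ and $\varphi\in W^{1,\infty}$,*
$$\Big|\int\varphi\,\omega_u(t)-\sum\gamma_a\varphi(X_a(t))\Big|\le K^{-1}\|\varphi\|_{W^{1,\infty}}.$$

The rest of this section proves the proposition.

### 3.1. Set-up

**Parameters.** The letter $P$ denotes a power of $K$ with an absolute exponent. It may change from line to line, and it does not depend on the choices below. Take $\tau=TK^{-C_1}$, with the integer $C_1$ so large that $P\tau\le1/10$ for every $P$ that occurs. Set
$$w=\tau^2,\qquad\kappa=\tau^5,\qquad L=\tau^{-10},\qquad\delta=\tau^{13}/(8K^3).$$
The letter $Q$ denotes a power of $K$ whose exponent may depend on $C_1$. Take $d=K^{-C_2}$ so that $Q\le d^{-1/100}$ for every $Q$ that occurs. All vortices will start as discs of the radius $\epsilon$ given by Lemma 4 with $M=d^{-2}$. Thus $\log(1/\epsilon)\le C\log K$. The position of a vortex means its barycentre.

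**Mirrors.** Call $[k\tau,(k+1)\tau]$ *block $k$*. For each block $k$ and each $a\le n$, choose a unit vector $\mathbf e_{ka}$. We require the four directions $i^l\mathbf e_{ka}$ to make an angle at least $1/(10K)$ with each $X_b(k\tau)-X_a(k\tau)$, and at least $5w$ with all previously chosen directions. The excluded angles have measure at most $0.8+P\tau$, so this is possible.

Given $c_{ka}$ in the closed unit disc, place four *mirrors* of strengths $(-1)^l\kappa$ at
$$X_a(k\tau)+L\,i^l\mathbf e_{ka}\exp(iwc^l),\qquad(c^0,c^1,c^2,c^3)=(\operatorname{Re}c_{ka},\operatorname{Im}c_{ka},0,0).$$
There are at most $P/\tau$ mirrors. During block $k$, give weight $\Gamma^2/(8n)$ to the pair formed by $a$ and each of these four mirrors. All the weights now add up to $\Gamma^2$.

The original vortices start at $X(0)$. They and the mirrors are the *slow* vortices, with positions $x_j(t)$. Let $\hat X(s)$ consist of $X(s)$ and the mirror positions for $c=0$. Put
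$$D(s)=d\exp\big([H(X(0))-H(X(s))]/\Gamma^2\big)\in[0.6d,1.7d].$$

**Itinerary.** Split each block into *steps* of length between $\sqrt d$ and $2\sqrt d$. For a step $I=[s,s']$, form a closed walk based at vortex $1$. It runs back and forth along each pair $ab$, traversing it
$$2\left\lfloor\frac{\int_I\alpha_{ab}}{4\Gamma D(s)\,|\hat X_a(s)-\hat X_b(s)|}\right\rfloor\tag{3}$$
times, and it uses at most $Q$ further visible pairs to connect these runs. It has at most $Qd^{-1/2}$ links.

Concatenate these walks into a sequence $j_0,j_1,\dots,j_{m_*}$. *Flight $m$* goes from $j_m$ to $j_{m+1}$. Its scheduled time $s_m$ is the left endpoint of its step. Append a dummy visible flight with $s_{m_*}=T$. The itinerary does not depend on $c$.

Say that $x$ is *on schedule at $s$* if $|x_a-X_a(s)|\le\delta$ for $a\le n$, and each mirror is within $\tau^3$ of its own initial position. If this holds at $s_m$, the slow vortices are $1/Q$-separated, and the segment of flight $m$ is at distance at least $1/Q$ from all other slow vortices. Moreover, its endpoints $a,b$ satisfy
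$$|x_a-x_b|=|\hat X_a(s_m)-\hat X_b(s_m)|\,(1+O(P\delta)).\tag{4}$$
For a mirror flight, (4) holds because $X_a$ moves by at most $P\tau$ in a block. Rotating the mirror by an angle $w$ therefore changes the length by at most $P\tau w$, and $\tau^3/L\le P\delta$.

**The dipole.** Add vortices of strengths $\pm\Gamma$ at $y\pm iq$, and put $\zeta_j=(x_j-y)/q$. The solution is *ready for flight $m$* at a given time if all vortices have so far stayed $d^2$-separated and:

* (R1) $x$ is on schedule at $s_m$;
* (R2) $\operatorname{Re}\zeta_{j_m}=-d^{-3/4}$ and $|\operatorname{Im}\zeta_{j_m}|\le d^{-3/4}$;
* (R3) the aiming angle $\theta_m=\arg\big(q/(x_{j_{m+1}}-x_{j_m})\big)$ satisfies $|\theta_m|\le d^{1/5}$.

Initially take $|q|=d$, $\zeta_{j_0}=-d^{-3/4}$ and $\theta_0=p\,d^{1/5}$, where $p\in[-1,1]$. This defines a family of exact patch solutions, parametrized by $(p,c)\in[-1,1]\times\mathcal D$, where $\mathcal D$ is a product of closed discs. All positions are continuous in $(t,p,c)$.

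### 3.2. One flight

Suppose the solution is ready for flight $m$ at time $t_m$. Write $a=j_m$, $b=j_{m+1}$, $q_m=q(t_m)$, $\ell=|x_b-x_a|(t_m)$, $\zeta=\zeta_b$ and $\sigma=\gamma_b/\Gamma$. Then $1/Q\le|\sigma|\le\sigma_0$.

The Hamiltonian of all the vortices is conserved up to $\epsilon$. At the times $0$ and $t_m$, the terms involving the dipole add up to $\Gamma^2\log(2|q|)+O(Qd^{3/4})$. The remaining terms involving mirrors have changed by $O(P\tau^{14})$. Hence
$$|q_m|=D(s_m)(1+O(P\delta)).\tag{5}$$

We work under the bootstrap assumptions
$$t-t_m\le Qd,\quad \tfrac d3\le|q|\le3d,\quad|\zeta\pm i|\ge10^{-4},\quad|y-x_j|\ge\tfrac14d^{1/4}\ \ (j\ne b).\tag{6}$$
Lemma 4 gives
$$\dot{\bar q}=\frac{-i\gamma_b}{q(1+\zeta^2)}+O(Qd^{1/2}),\qquad
\dot{\bar y}=\frac\Gamma{2q}+\frac{i\gamma_b\zeta}{q(1+\zeta^2)}+O(Qd^{-1/4}),$$
and the dipole contributes $2\Gamma/(q(1+\zeta^2))$ to $\dot{\bar x}_b$. With $U(x)$ computed from the slow vortices only, it follows that
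$$\dot x_j=U_j(x)+O(Qd^{1/2})\ \ (j\ne b),\qquad\frac{d}{dt}\Big(x_b+\frac{2i\Gamma}{\gamma_b}q\Big)=U_b(x)+O(Qd^{1/2}).\tag{7}$$
In particular, slow vortices move by at most $Qd$ during the flight, and $|\zeta|\le Q/d$.

Introduce the fast time $\rho=\int_{t_m}^t\Gamma/(2|q|^2)$, and denote $\rho$-derivatives by primes. Then
$$\bar\zeta'=-1+\frac{4(1+\sigma\operatorname{Im}\zeta)}{1+\zeta^2}+O(Qd^{1/2}),\qquad(\log\bar q)'=\frac{-2i\sigma}{1+\zeta^2}+O(Qd^{3/2}).\tag{8}$$
Note that $|\zeta'+1|\le1/4$ whenever $|\zeta|\ge5$.

**Approach.** This phase lasts until $\operatorname{Re}\zeta=10$. Integrating (8) and using (R2), we get
$$\zeta=\frac{\ell}{|q_m|}\exp(-i\theta_m)-\rho+O(d^{-3/4}),\qquad\log\frac q{q_m}=O\Big(\frac{|\sigma|}{\operatorname{Re}\zeta}+Qd^{1/2}\Big).\tag{9}$$
So $y=x_b-q\zeta$ stays within $Qd^{1/5}$ of the segment $[x_a,x_b]$. By the equation for $y$, the quantity $\operatorname{Re}((y-x_a)/q_m)$ increases from $d^{-3/4}$. Thus (6) persists. By (9), the phase takes time $2|q_m|\ell\,\Gamma^{-1}(1+O(Qd^{1/5}))$.

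**Capture.** Suppose that $|\operatorname{Im}\zeta|\le10$ at the end of the approach. Let $\Theta$ be the further fast time needed to reach $\operatorname{Re}\zeta=-10$, capped at $100/|\sigma|$. The lines $\operatorname{Re}\zeta=\pm10$ can only be crossed transversally and leftwards. Consider
$$G(\zeta)=\frac1\sigma\log(1+\sigma\operatorname{Im}\zeta)+2\log\frac{|\zeta-i|}{|\zeta+i|}.$$
Without its error term, the first equation in (8) reads $i\bar\zeta'=2(1+\sigma\operatorname{Im}\zeta)\,\partial_\zeta G$, which conserves $G$. So $G$ changes by $O(Qd^{1/2})$ in this phase, and $|G|\le11$. This forces $|\operatorname{Im}\zeta|\le12$ and $|\zeta\pm i|\ge10^{-3}$.

Equation (8) also gives
$$\big(\log[\,|q|^2(1+\sigma\operatorname{Im}\zeta)]\big)'=O(Qd^{1/2}),\qquad(\arg q)'=\frac\sigma2\big(1+\operatorname{Re}\zeta'+O(|\sigma|)\big).$$
Hence $|q|$ changes by a factor $1+O(|\sigma|)$, so (6) persists, and $q$ turns by $\sigma\Theta/2+O(|\sigma|)$.

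The flight *succeeds* if the capture starts with $|\operatorname{Im}\zeta|\le10$ and $\Theta\le50/|\sigma|$.

**Departure.** After a successful capture, $\operatorname{Re}\zeta$ decreases from $-10$ and reaches $-d^{-3/4}$ at a time that we call $t_{m+1}$. Meanwhile $\log q$ changes by $O(|\sigma|)$, and $y$ stays within $Cd^{1/4}$ of $x_b$. So (6) persists, and (R2) holds for flight $m+1$.

Capture and departure together take time at most $Qd^{5/4}$. For a successful flight we therefore have
$$t_{m+1}-t_m=\frac{2|q_m|\ell}\Gamma\big(1+O(Qd^{1/5})\big),\qquad\text{total turning of }q=\frac{\sigma\Theta}2+O(|\sigma|).\tag{10}$$

Let $\mathcal G_0=[-1,1]\times\mathcal D$ and $t_0=0$. Let $\mathcal G_{m+1}$ be the set of parameters in $\mathcal G_m$ for which flight $m$ succeeds and the solution is ready for flight $m+1$ at $t_{m+1}$. By transversality and induction, $\mathcal G_m$ is compact and $t_m$ is continuous on it. Likewise $\Theta$ is continuous where it is defined.

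### 3.3. Steering

A *continuum* is a nonempty compact connected set. We use the following fact.

> If $f$ is a continuous real function on a continuum and its range contains $[\alpha,\beta]$, then some subcontinuum has image exactly $[\alpha,\beta]$.

Otherwise the cut wire theorem [22, Theorem 5.2] splits $f^{-1}[\alpha,\beta]$ into disjoint compact sets containing $f^{-1}(\alpha)$ and $f^{-1}(\beta)$ respectively. Adjoining $\{f\le\alpha\}$ and $\{f\ge\beta\}$ to them disconnects the continuum.

**Lemma 7.** *Let $\mathcal C\subset\mathcal G_m$ be a continuum on which $\theta_m$ takes both values $\pm d^{1/5}$. There is a subcontinuum on which flight $m$ succeeds and the range of $\theta_{m+1}$ is exactly $[-d^{1/5},d^{1/5}]$.*

*Proof.* By (9), the value of $\operatorname{Im}\zeta$ at the end of the approach takes both signs on $\mathcal C$ with size at least $d^{-4/5}/Q$. Pass to a subcontinuum on which its range is $[-10,10]$.

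For the entry values $\pm10$ we have $\pm G\ge9$. These orbits stay in $\pm\operatorname{Im}\zeta>5$, so they have $\Theta<30$.

Suppose that $\Theta<100/|\sigma|$ on the whole subcontinuum. The variation of $\arg(\zeta-i)$ during capture is then a continuous function. It never vanishes, because $\zeta-i$ starts in the right half-plane and ends in the left one. But it has opposite signs for the entry values $10$ and $-10$. This is a contradiction.

We may therefore pass to a subcontinuum on which $\Theta$ has range $[30,50/|\sigma|]$. There the flight succeeds. The directions of $q_m$ and of the next segment each stay within $1/10$ of a constant. By (10), a continuous lift of $\theta_{m+1}$ has a range of length at least $20$. This range contains an interval $2\pi k+[-d^{1/5},d^{1/5}]$. Apply the fact once more. ∎

### 3.4. Feedback

Put
$$g_{ka}=\frac{\Gamma^2w\tau}{8n\gamma_aL}\,\mathbf e_{ka},\qquad\text{so that }|g_{ka}|\ge\delta .$$
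Let $m(k)$ be the first flight of block $k$. On $\mathcal G_{m(k)}$ define
$$\Phi_{ka}(p,c)=-\frac{x_a(t_{m(k)})-X_a(k\tau)}{g_{ka}}.$$
This function is continuous and takes values in the closed unit disc. By Tietze's theorem, these functions extend to a continuous map $\Phi:[-1,1]\times\mathcal D\to\mathcal D$.

**Lemma 8.** *Suppose that $(p,c)\in\mathcal G_m$, that $\Phi(p,c)=c$, and that flight $m$ succeeds. Then (R1) holds for flight $m+1$ at time $t_{m+1}$.*

*Proof.* Let $I=[s,s']$ be a step in block $k$ that is completed by time $t_{m+1}$. Let $t(s)$ and $t(s')$ be the actual times at which it begins and ends. Summing (10), and using (3), (4), (5) and $\sum\alpha_{ab}=\Gamma^2$, we get
$$t(s')-t(s)=|I|\,(1+O(P\delta)).\tag{11}$$

Next integrate (7) over the flights of $I$ and regroup the terms containing $q$. Up to boundary terms $O(Qd)$, a flight $m'$ from $a$ to $b$ adds $-2i\Gamma q_{m'}$ to $\gamma_ax_a$, and the opposite amount to $\gamma_bx_b$. By (R3) and (5),
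$$-2i\Gamma q_{m'}=2\Gamma D(s)\,|x_a-x_b|\,\mathcal B(x_a-x_b)\,(1+O(P\delta)).$$
By (3) and (4), all the flights along $ab$ together add to $\gamma_ax_a$ the amount
$$\Big(\int_I\alpha_{ab}\Big)\mathcal B(x_a-x_b)(1+O(P\delta))+O(Qd).$$

Let $a\le n$. The non-mirror terms and $U_a$ reproduce $\int_I\dot X_a$ up to $O(P\delta|I|)$, by (2) and (11). The velocity induced directly by the mirrors is $O(P\kappa/(\tau L))=O(P\tau^{14})$. For the four mirrors $b$ belonging to $(k,a)$, the leading terms cancel:
$$\sum_b\mathcal B(x_a-x_b)=-\frac iL\mathbf e_{ka}\sum_{l=0}^3i^l\exp(iwc^l)+O(L^{-2})=\frac wL\mathbf e_{ka}c_{ka}+O(\tau^{14}).$$
So the error $\xi_a(s)=x_a(t(s))-X_a(s)$ satisfies
$$\xi_a(s')-\xi_a(s)=\frac{|I|}\tau g_{ka}c_{ka}+O(P\delta|I|).$$

The fixed point condition says that $g_{ka}c_{ka}=-\xi_a(k\tau)$. Within block $k$ it follows that
$$\xi_a(s)=\Big(1-\frac{s-k\tau}\tau\Big)\xi_a(k\tau)+O(P\tau\delta).$$
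Thus $|\xi_a|\le P\tau\delta$ at the ends of blocks, and $|\xi_a|\le\delta/2$ at the ends of all steps.

A mirror moves during $I$ by at most
$$P|I|\Big(\frac1L+\frac{\kappa}{\tau wL}+\frac1{\kappa L}\Big)\le P\tau^5|I|,$$
and hence by at most $\tau^3/2$ in total. During an incomplete step, every slow vortex moves by at most $Q\sqrt d$. This proves (R1). ∎

### 3.5. Proof of Proposition 6

Browder's theorem [4] states the following. If $\mathcal D$ is a compact convex subset of a Euclidean space and $\Phi:[-1,1]\times\mathcal D\to\mathcal D$ is continuous, then $\{(p,c):\Phi(p,c)=c\}$ contains a continuum that meets both $p=-1$ and $p=1$.

Starting from this continuum, Lemmas 7 and 8 give nested continua of fixed points in $\mathcal G_0,\mathcal G_1,\dots,\mathcal G_{m_*}$. Take a point of the last one. By (11), $|t(s)-s|\le P\delta$. So for $t\le T-1/K$ we have $|x_a(t)-X_a(t)|\le P\delta$ and $|q|\le3d$. The mirrors have total absolute strength at most $P\tau^4$. With Lemma 4, this gives the second estimate of the proposition, with room to spare.

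The strengths of all the vortices sum to zero, and the initial energy is
$$\|u\|^2=4\pi H(z(0))+2\pi\sum_j\gamma_j^2\Big(\log\frac1\epsilon+\frac14\Big),$$
where $z$ and the sum include all the vortices. The dipole and the mirrors contribute $O(\Gamma^2\log K)$. This gives the first estimate.

Finally, mollify the initial vorticity at a sufficiently small scale. By continuous dependence, both estimates persist. ∎

## 4. Making the stress small

**Proposition 9.** *Let $e>0$ be smooth on $[0,T]$, and let $u$ be the velocity of a subsolution with total energy at most $e$. There are smooth subsolutions $(v,R)$ with total energy exactly $e$ that approximate it arbitrarily well: $v\to u$ in $C_w$, $v(0)\to u(0)$ in $L^2$, and the fluxes converge in distributions.*

*For each of them and for large $\lambda$, there are smooth symmetric tensors $A_\lambda,R_\lambda$, with no sign condition, such that $v_\lambda=v+\operatorname{div}A_\lambda$ is divergence-free, $(v_\lambda,R_\lambda)$ solves (1), and:*

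* *$A_\lambda$, $R_\lambda$ and $\operatorname{curl}v_\lambda$ are supported in a fixed ball;*
* *$|v_\lambda|\le C$, and each derivative of $v_\lambda$ and $R_\lambda$ is bounded by a power of $\lambda$;*
* *$|A_\lambda|+|R_\lambda|+\big|\|v_\lambda(t)\|^2-e(t)\big|\le C/\lambda$;*
* *$v_\lambda\to v$ in $C_w$, and $v_\lambda\otimes v_\lambda\to v\otimes v+R$ in distributions.*

*Proof.* We may add tensors $\alpha\,\mathrm{Id}+\nabla^2\beta$ to any stress, since their divergences are gradients.

**Smoothing.** Multiply the velocity and the flux by a constant slightly less than $1$, so that the energy bound becomes strict. Replace them by $\theta u(\theta t)$ and $\theta^2S(\theta t)$, with $\theta<1$ close to $1$, to lengthen the time interval. Mollify in space, and then one-sidedly in time. Jensen's inequality preserves $S\ge u\otimes u$. The flux is now smooth, with all derivatives in $C_tL^1$.

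Cut the flux off at a large radius to get $S'$, and approximate the initial velocity by a divergence-free $v(0)\in C_c^\infty$. With $\mathbb P$ the Leray projection, set
$$v(t)=v(0)-\int_0^t\mathbb P\operatorname{div}S'.$$
This changes the velocity arbitrarily little in $C_tL^2$. So $R'=S'-v\otimes v$ is nonnegative up to an error that is arbitrarily small in $C_tL^1$.

The vorticity of $v$ has compact support and mean zero. Outside a ball, $\bar v$ is therefore holomorphic and $O(|x|^{-2})$. There $\bar v^2/2$ has a second primitive of size $O(|x|^{-2})$, whose real part $\beta$ satisfies
$$v\otimes v=\tfrac12|v|^2\,\mathrm{Id}+\nabla^2\beta .$$
Let $\varphi$ be a cutoff at a very large scale, and add $\frac12(1-\varphi)|v|^2\mathrm{Id}+\nabla^2((1-\varphi)\beta)$ to $R'$. This is small in $C_tL^1$ and makes $R'$ compactly supported. Then add a smooth compactly supported multiple of the identity, small in $C_tL^1$, to make $R'\ge0$.

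Finally, take $\chi\in C_c^\infty$ equal to $1$ on the support of $R'$, and set
$$R=\chi^2\tilde R,\qquad\tilde R=R'+c(t)\,\mathrm{Id},$$
with $c(t)>0$ chosen so that the total energy equals $e(t)$. By enlarging the support of $\chi$, we make $c$ as small as we like. This proves the first assertion.

**Oscillations.** Every positive definite matrix lies in the open cone spanned by $\xi^\perp\otimes\xi^\perp$ for some triple of unit vectors $\xi$, and this persists when the triple is perturbed. Use a quadratic partition of unity on the compact range of $\tilde R$. We get disjoint finite sets $\Xi_0,\Xi_1$ of unit vectors, with no two vectors in their union parallel, and smooth functions $b_\xi$ with
$$\tilde R=\sum_{\xi\in\Xi_l}b_\xi^2\,\xi^\perp\otimes\xi^\perp,\qquad l=0,1.$$

Choose $\chi_0\in C_c^\infty(-1,1)$ with $\sum_k\chi_0(t-k)^2=1$. For $J=(k,\xi)$ with $\xi\in\Xi_{k\bmod2}$, set
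$$a_J=\sqrt2\,\chi_0(\lambda t-k)\,\chi\,b_\xi,\qquad\phi_J=\xi\cdot\big(x-(t-k/\lambda)v\big).$$
On the support of $a_J$ we have $\nabla\phi_J=\xi+O(1/\lambda)$ and $\partial_t\phi_J=-\xi\cdot v+O(1/\lambda)$. Define
$$g=\lambda^{-6}\sum_Ja_J\sin(\lambda^2\phi_J),\qquad A_\lambda=-\nabla\nabla^\perp g-(\nabla\nabla^\perp g)^T,\qquad V=\operatorname{div}A_\lambda=-\Delta\nabla^\perp g.$$
Up to errors $O(1/\lambda)$,
$$V=\sum_Ja_J\,\xi^\perp\cos(\lambda^2\phi_J),\qquad
\partial_tA_\lambda+v\otimes V+V\otimes v=\sum_J2a_J(\xi^\perp\!\cdot v)\,\xi^\perp\otimes\xi^\perp\cos(\lambda^2\phi_J).$$

The field $v+V$ solves (1) with the stress
$$R-V\otimes V-\partial_tA_\lambda-v\otimes V-V\otimes v.$$
The non-oscillating part of $V\otimes V$ cancels $R$. Up to $O(1/\lambda)$, what remains at each time is a bounded number of terms $b\,\mathsf M\cos(\lambda^2\phi)$. Here $\phi$ is $\phi_J$, $2\phi_J$ or $\phi_J\pm\phi_{J'}$, and $\nabla\phi=\eta+O(1/\lambda)$ for a constant vector $\eta\ne0$. The constant symmetric matrix $\mathsf M$ has $\eta$ as an eigenvector. For the mixed terms, this holds because $\xi\pm\xi'$ are eigenvectors of $\xi^\perp\otimes\xi'^\perp+\xi'^\perp\otimes\xi^\perp$.

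Thus $\mathsf M=\alpha\,\mathrm{Id}+\beta\,\eta\otimes\eta$ for some constants $\alpha,\beta$, and
$$b\,\mathsf M\cos(\lambda^2\phi)=\alpha b\cos(\lambda^2\phi)\,\mathrm{Id}-\beta\lambda^{-4}\nabla^2\big(b\cos(\lambda^2\phi)\big)+O(1/\lambda).$$
Discarding the first two terms gives $R_\lambda=O(1/\lambda)$. The energy estimate and the convergences follow by integrating the oscillating terms by parts. ∎

## 5. Shadowing by exact solutions

**Proposition 10.** *Let $e\equiv E$ in Proposition 9. There are smooth solutions $u_\lambda$ with $\sup_{t\le T}\|u_\lambda(t)-v_\lambda(t)\|\to0$.*

*Proof.* Drop the index $\lambda$, and let $\omega,\psi$ be the vorticity and stream function of $v=v_\lambda$. Put
$$\Gamma=\lambda^{-1/3},\quad N=\lceil\exp(\log^2\lambda)\rceil,\quad K=N^{10},\quad h=N^{-1/20},\quad r=N^{-13/10}.$$
Every fixed power of $\lambda$ is $N^{o(1)}$. In this proof, $\lesssim$ hides a factor $N^{o(1)}$. We construct a controlled motion.

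**Step 1: the stress as a pair force.** Let $\Pi=R/(2\pi)+C\lambda^{-1}\varphi\,\mathrm{Id}$, with a fixed cutoff $\varphi$ and a constant $C$ chosen so that $\Pi\ge0$. Then
$$\partial_t\omega+\operatorname{div}(\omega v+iF)=0,\qquad F=-\operatorname{div}\Pi-\tfrac12\nabla\operatorname{tr}\Pi.$$
Take a radial bump function $\varrho\ge0$ with $\int\varrho\,z_1^2z_2^2=1$, and set
$$W(t,x,y)=h^{-6}\varrho\Big(\frac{x-y}h\Big)\;\Pi\Big(t,\frac{x+y}2\Big):(x-y)\otimes(x-y).$$
This kernel is symmetric and nonnegative. Taylor expansion of $\Pi$ gives
$$\Big|\int W\,(x-y)\,dy-F(x)\Big|\lesssim h,\qquad\int W\,|x-y|^2dy\le\frac C\lambda.\tag{12}$$

Let $\Omega(t)$ be the image of a large fixed disc under the flow of $v$. Since $|v|\le C$, it stays in a fixed ball and contains a unit neighbourhood of the supports of $\omega$ and $\Pi$. Put
$$\omega_*=1+2\sup|\omega|,\qquad\omega^-=\omega_*1_{\Omega(t)},\qquad\omega^+=\omega+\omega^-.$$
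These nonnegative densities have equal mass. They solve the continuity equations with the smooth velocities $v^-=v$ and $v^+=v+iF/(\omega+\omega_*)$.

**Step 2: sampling.** For each sign, sample $N$ independent points with law proportional to $\omega^\pm(0)$, and move them with $v^\pm$. Give them strength $\pm\gamma$, where $\gamma=\omega_*|\Omega|/N$. At each time the points $X_a(t)$ are independent, with densities bounded by $C$. Their speeds are $\lesssim1$. Choose a grid of $\lesssim1/r$ times, between which each point moves by at most $r/4$. With probability tending to one, the following three statements hold.

1. For each of finitely many prescribed functions $f(t,x,y)$ with $|f|\lesssim N^{1/4}$ and Lipschitz constant at most $N$, and for each sign,
$$\Big|\gamma\sum_{b\in\pm}f(t,x,X_b(t))-\int f\,\omega^\pm dy\Big|\le N^{-1/5}$$
for all $t$ and all $x$ in a fixed ball. Indeed, Hoeffding's inequality gives a failure probability $\exp(-N^{1/10-o(1)})$ at each point of a net of polynomial size.

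2. The number of pairs that ever come within distance $r$ is $\lesssim N^{7/10}$. Such a pair is within $2r$ at a grid time, so the expected number is $\lesssim N^2r$. Apply Markov's inequality.

3. At each grid time,
$$\Sigma:=N^{-2}\sum_{a\ne b}\frac{1_{\{r/2\le|X_a-X_b|\le2N^{-1/4}\}}}{|X_a-X_b|}\le h.$$
Indeed, $\mathbb E\Sigma\le CN^{-1/4}$ and $\operatorname{Var}\Sigma\le C(N^{-2}\log N+N^{-3/2})$. Chebyshev's inequality gives a failure probability $CN^{-7/5}$ at each of $\lesssim N^{13/10}$ times.

Fix such a sample, and delete the points involved in statement 2. The remaining points form the *cloud*, and they are $r$-separated at all times. The deleted strength is $\lesssim N^{-3/10}$, so statement 1 still holds with error $\lesssim h$. For two positive points put
$$\alpha_{ab}=\frac{\gamma^2\,W(t,X_a,X_b)\,|X_a-X_b|^2}{\omega^+(X_a)\,\omega^+(X_b)},$$
and put $\alpha_{ab}=0$ for all other pairs.

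We use statement 1 for the functions
$$\frac{i(x-y)}{\max(|x-y|,N^{-1/4})^2},\quad\log\max(|x-y|,N^{-1/4}),\quad\frac{W\,(x-y)}{\omega(y)+\omega_*},\quad\frac{W\,|x-y|^2}{\omega(y)+\omega_*},\quad\psi(t,y).$$
Statement 3, at the nearest grid time, controls the pairs closer than $N^{-1/4}$. With (12) we obtain, uniformly in $t$,
$$\sum_a\Big|\gamma_a(\dot X_a-U_a(X))-\sum_b\alpha_{ab}\mathcal B(X_a-X_b)\Big|\lesssim h,\qquad\sum_{a<b}\alpha_{ab}\le\frac C\lambda,\tag{13}$$
$$\big|4\pi H(X)-\|v\|^2\big|+\Big|2\pi\sum_a\gamma_a\psi(X_a)+\|v\|^2\Big|\lesssim h.\tag{14}$$

**Step 3: making (2) exact.** Put $L_0=N^{1/30}$. Add four *anchors* of strengths $(-1)^lN^{-1/60}$, located within distance $1$ of the points $i^lL_0$. Adjust one strength by $\lesssim N^{-3/10}$ so that all the strengths sum to zero. Wherever the anchors are in their discs, (13) still holds with the first sum taken over the cloud. Also (14) holds with error $\lesssim N^{-1/60}$, and (C1) holds.

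Fix a time and the positions of the anchors. A weight $\alpha_{ab}=f|X_a-X_b|$ contributes terms of size $f$ to (2), which we call *forces*. Replace it by the weights $f|Y_{l+1}-Y_l|$ along the visible chain of Section 3. The total weight at most doubles. If $\mathbf e_l$ are the directions of the links and $\mathbf e$ is that of the original segment, then
$$\sum_l|Y_{l+1}-Y_l|\,|\mathbf e_l-\mathbf e|^2=2\big(\text{length of the chain}-|X_a-X_b|\big)\le4n/K.$$
Since links have length at least $r$, the forces change by at most $fN^{-2}$ in $\ell^1$.

Make this replacement for all the weights. Their forces sum to at most $1/r$, so (13) is preserved, and now only visible pairs carry weight.

Seen from a cloud point, the directions of the four anchors are close to $1,i,-1,-i$. So any family $\mathbf f$ of forces on the cloud is produced exactly by nonnegative cloud–anchor weights, with total force at most $C|\mathbf f|_{\ell^1}$ and total weight at most $CL_0|\mathbf f|_{\ell^1}$. Replacing these by visible chains leaves an error at most $\frac12|\mathbf f|_{\ell^1}$. Iterating removes the error in (13) completely. The additional weight is $\lesssim L_0h=N^{-1/60}$.

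The total weight is now at most $C/\lambda<\Gamma^2/2$. Put the remainder on a pair of adjacent anchors, which is visible.

Thus, for each time and each position of the anchors, there are weights that satisfy (C3), the sum condition in (2), and the equations in (2) for the cloud. The set of such weights is compact and convex. It has a closed graph, because visibility is a closed condition. The equations in (2) for the anchors therefore form an upper semicontinuous differential inclusion with nonempty compact convex values. Such an inclusion has a Lipschitz solution, with a measurable choice of weights [3]. The anchor speeds are $\lesssim N^{-1/60}$, so anchors starting at $i^lL_0$ stay in their discs on $[0,T]$.

**Step 4: conclusion.** By (14), $|4\pi H(X(t))-E|\le C/\lambda$, which gives (C2). So we have a controlled motion, and Proposition 6 gives a smooth solution $u$ with
$$\|u\|^2=E+O(\lambda^{-2/3}\log^2\lambda).$$
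Since $\|\psi\|_{W^{1,\infty}}\lesssim1$, Proposition 6 and (14) also give
$$\langle u(t),v(t)\rangle=-2\pi\int\psi\,\omega_u=E+o(1)$$
uniformly for $t\le T-1/K$. Hence $\|u-v\|\to0$ uniformly on that interval. To cover $[0,T]$, replace $u$ by the solution $\theta u(\theta t)$ with $\theta=1-1/(KT)$, and use $\|\partial_tv\|\lesssim1$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Combine Propositions 9 and 10 with a diagonal argument. ∎

**Proof of Corollary 2.** For (a), apply Theorem 1 with $R=0$. Weak convergence together with $|u_n|^2\to|u|^2$ in distributions gives local strong convergence.

For (b), a limit of smooth solutions in $C_tL^2$ is clearly a weak solution with constant energy. Conversely, such a weak solution lies in $C_tL^2$. Apply Theorem 1 with $E=\|u\|^2$. Convergence in $C_w$ and convergence of the norms give convergence in $C_tL^2$.

In (c), necessity follows by passing to a weak-$*$ limit of $u_n\otimes u_n$ and using the energy inequality. For sufficiency, apply Theorem 1 with $E=\|u_0\|^2$. The initial data converge weakly and their norms converge, so they converge strongly. (The case $E=0$ is trivial.)

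In all cases we may replace $u_n$ by $u^{\nu_n}[u_n(0)]$, with $\nu_n\to0$ so small that the two differ by at most $1/n$ in $C_tL^2$. ∎

**Proof of Theorem 3.** Fix $u_*\in L^2_\sigma$ and $E>\|u_*\|^2$. Let $e$ be smooth and strictly decreasing, with $e(0)=E$ and $e(T)>\|u_*\|^2$. Every $b\in L^2_\sigma$ with $\|b\|^2\le e(T)$ is the initial value of an element of $\mathcal S_e$, since $\emptyset\ne\mathcal A(b)\subset\mathcal S_e$.

*Choice of the datum.* The sets
$$\Big\{u\in\mathcal S_e:\inf_t\big(\|u(t)\|^2-e(t)\big)>-1/k\Big\}\tag{15}$$
are open by lower semicontinuity. They are also dense. To see this, apply Proposition 9 to $\theta u\in\mathcal S_{\theta e}$ with $\theta<1$ close to $1$. Adding a compactly supported $O(1/\lambda)$ multiple of the identity to $R_\lambda$ shows that $v_\lambda\in\mathcal S_e$ for large $\lambda$.

Let $O$ range over a countable base of $\{u\in C_w:\sup_t\|u\|^2\le E\}$, and put
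$$V_{O,k}=\{u\in\mathcal S_e:\ u^\nu[u(0)]\in O\text{ for some }0<\nu<1/k\}.$$
For fixed $\nu$, weak convergence of the data implies $C_w$-convergence of the Leray solutions, by compactness and two-dimensional uniqueness. So $V_{O,k}$ is open, and its boundary is nowhere dense.

By Baire's theorem, there is a dense set of $\bar u\in\mathcal S_e$ that lie in all the sets (15) and in none of the boundaries $\partial V_{O,k}$. Such a $\bar u$ has $\|\bar u(t)\|^2=e(t)$, so it is a weak solution. Put $u_0=\bar u(0)$. We can choose $u_0$ weakly close to $u_*$, and then $\|u_0-u_*\|^2$ is close to $E-\|u_*\|^2$. Hence the data obtained in this way are dense in $L^2_\sigma$.

*Every $u\in\mathcal A(u_0)$ is a limit point.* Let $u\in O$ and fix $k$. For $\theta<1$ close to $1$, the field $\theta u(\theta t)$ lies in $O\cap\mathcal A(\theta u_0)$. By Corollary 2(c), there are $\nu<1/k$ and $b$ with $\|b\|^2\le e(T)$ such that
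$$u^\nu[\theta u_0+(1-\theta)b]\in O.$$
Take $u'\in\mathcal S_e$ with $u'(0)=b$. Then $\theta\bar u+(1-\theta)u'\in V_{O,k}$. Letting $\theta\to1$ shows that $\bar u$ lies in the closure of $V_{O,k}$. It is not on the boundary, so $\bar u\in V_{O,k}$. Since $O$ and $k$ are arbitrary, $u$ is a limit point of $u^\nu[u_0]$ as $\nu\to0$.

*Statements (ii) and (iii).* The solution $\bar u$ gives (ii). For (iii), take $g\in C_c^\infty((0,T)\times\mathbb R^2)$ such that $\phi=\Delta\nabla^\perp g$ has $\operatorname{curl}\operatorname{div}(\phi\otimes\phi)\not\equiv0$. As in Section 4, $\phi$ is the divergence of a compactly supported symmetric tensor. So $\bar u+s\phi$ solves (1) with a stress of size $O(|s|)$ in $C_tL^1$, supported away from $t=0$. There $e<E$, so adding a multiple of the identity shows that $\bar u+s\phi\in\mathcal A(u_0)$ for small $|s|$. The Euler equation for this field is a nontrivial quadratic condition on $s$, so it holds for at most two values of $s$.

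*Statement (i).* We claim that the open sets
$$\Big\{u\in\mathcal A(u_0):\int_0^T(E-\|u\|^2)\,dt<1/k\Big\}\tag{16}$$
are dense in $\mathcal A(u_0)$. Given $u\in\mathcal A(u_0)$, replace it by $(1-\theta)u+\theta\bar u$ with $\theta>0$ small. Fix a small $t_0>0$. On $[t_0,T]$ the total energy is then at most some $E'<E$, which we may take as close to $E$ as we like.

Apply Proposition 9 on $[t_0,T]$ with the profile $E'$, so accurately that $b=u(t_0)-v(t_0)$ has norm much smaller than $E-E'$. Let $\chi(t)$ rise smoothly from $0$ at $t_0$ to $1$ at $2t_0$. The field
$$\tilde u=(1-\chi)v+\chi v_\lambda+b$$
solves the momentum equation with the flux
$$\tilde S=(1-\chi)(v\otimes v+R)+\chi(v_\lambda\otimes v_\lambda+R_\lambda)-\chi'A_\lambda .$$
We have $\int\operatorname{tr}\tilde S=E'+o(1)$ as $\lambda\to\infty$. By convexity, $\tilde S\ge\tilde u\otimes\tilde u$ up to an error $O(\|b\|)+o(1)$ in $C_tL^1$. Adding a multiple of the identity repairs this and keeps the total energy below $E$.

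Since $\tilde u(t_0)=u(t_0)$, we can continue $\tilde u$ by $u$ on $[0,t_0]$. The result lies in $\mathcal A(u_0)$ and is close to $u$. It lies in (16) if $t_0$ and $E-E'$ are small. This proves the claim.

So a residual subset of $\mathcal A(u_0)$ satisfies $\|u(t)\|^2=E$ for a.e. $t$. Its elements have $R=0$, so they are weak solutions. They are attained strongly in $L^2_{t,x}$, because $\|u^\nu(t)\|^2\le E$. They differ from $\bar u$, so the compact convex set $\mathcal A(u_0)$ has no isolated points. Hence this residual subset is uncountable. ∎
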